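\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathptmx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj*}{Sullivan Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ud}{\underline d}
\newcommand{\cG}{\mathcal G}
\newcommand{\wKO}{\widetilde{\mathrm{KO}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Transfer classes and complete intersections]{Transfer classes, Adams operations and the Sullivan conjecture on complete intersections}
\author{Claude}
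\date{Autonomous unpublished manuscript}

\begin{abstract}
The Sullivan conjecture predicts that a smooth complete intersection of complex dimension $n\ge 3$ is determined up to diffeomorphism by its total degree, its Pontryagin classes and its Euler characteristic. We prove the conjecture for $n\le 11$. We also prove it in every dimension when the total degree is not divisible by the sixth power of a prime. Both results are obtained from transfer classes $\Sigma_u(L)$, in twisted stable cohomotopy, of the power maps $L\to L^u$ of line bundles. These classes satisfy the functoriality formula $\Sigma_{uv}(L)=\Sigma_u(L)\Sigma_v(L^u)$. Using this formula and Adams operations we show that, at a prime $p$, the bordism class of a complete intersection is determined by its total degree, its Pontryagin classes and the $p$-parts of its degrees. We then show that the first two invariants determine the third unless the total degree is divisible by a high power of $p$. For $n\ge 12$ an explicit range of exponents of small primes remains open.
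\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation and main results}

Let $\ud=(d_1,\dots,d_k)$ be a list of positive integers and let $X_n(\ud)\subset\CP^{n+k}$ be a transverse intersection of hypersurfaces of these degrees. Thom observed that the diffeomorphism type of $X_n(\ud)$ depends only on $n$ and on the multidegree $\ud$. Different multidegrees can give the same manifold, as Libgober and Wood showed in \cite{LW}. The evident invariants are the total degree $d=d_1\cdots d_k$, the Euler characteristic and the Pontryagin classes. The class $p_i$ is an integer multiple of $x^{2i}$, where $x$ is the hyperplane class, and we regard it as that integer. The following statement is attributed to Sullivan; see \cite{CN}.

\begin{conj*}
Two complete intersections of complex dimension $n\ge3$ with the same total degree, Pontryagin classes and Euler characteristic are diffeomorphic.
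\end{conj*}

For $n=3$ this follows from the classification of Wall \cite{Wall} and Jupp \cite{Jupp}. Crowley and Nagy proved it for $n=4$ in \cite{CN}. The corresponding statement for homeomorphisms was obtained by Fang and Klaus \cite{FK} for $n=4$ and by Fang and Wang \cite{FW} for $n=5,6,7$. In arbitrary dimension, Kreck and Traving \cite[Theorem A]{Kreck}, \cite{Traving} proved the conjecture for highly divisible total degrees, namely when the $p$-adic valuation satisfies
\[
\nu_p(d)\ge \frac{2n+1}{2(p-1)}+1\quad\text{for every prime $p$ with } p(p-1)\le n+1.
\]
Further evidence comes from Baraglia \cite{Bar}, who showed that the $\alpha$-invariant depends only on the total degree and the Pontryagin classes.

Our approach has a formal analogue in the treatment of the signature orientation $\sign_K$ by Albin, Banagl and Piazza \cite{ABP}. They attach a transfer class to a map, prove that these classes multiply under composition and obey base change, and compare orientations by means of an Adams operation. A complete intersection is a branched cover of $\CP^n$, and its total degree and Pontryagin classes carry exactly the same information as the image of $\sign_K(X_n(\ud))$ in the K-homology of $\CP^n$ (see \S\ref{ss:prelude}). The diffeomorphism type depends on a refinement of this image in stable cohomotopy. We therefore set up a calculus of transfer classes over the sphere spectrum, and use it to decide when the refinement contains no new information. The outcome is as follows.

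\begin{thm}\label{thm:low}
The Sullivan Conjecture holds for $3\le n\le 11$.
\end{thm}

\begin{thm}\label{thm:sixth}
The Sullivan Conjecture holds for every $n\ge 3$ if the total degree is not divisible by the sixth power of a prime.
\end{thm}

The proofs proceed one prime at a time. Let $j_p(n)$ be the least integer $j\ge0$ such that $p^j(p-1)>n$. For odd $p$ put $\lambda_p(s)=(2p-2)s-2$. Put $\lambda_2(s)=2s-1,\ 2s-1,\ 2s-2,\ 2s-3$ according as $s\equiv0,1,2,3 \pmod 4$.

\begin{thm}\label{thm:criterion}
Let $n\ge4$. The Sullivan Conjecture holds in dimension $n$ and total degree $d$ if every prime $p$ satisfies at least one of the following conditions:
\begin{enumerate}
\item[(a)] $\nu_p(d)\le 2j_p(n)+1$;
\item[(b)] $p$ is odd and $n<(p-1)(p^2-p-1)$;
\item[(c)] $2n<\lambda_p(\nu_p(d))$.
\end{enumerate}
\end{thm}

Condition (c) is essentially that of Kreck and Traving. The main point is condition (a), which we reach in three steps.
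\begin{itemize}
\item For $u$ prime to $p$, the normalized transfer class $u^{-1}\Sigma_u(L)$ extends from line bundles to a homomorphism defined on the K-theory of $\CP^n$. Functoriality expresses all these homomorphisms through one of them and Adams operations.
\item Consequently, two multidegrees with the same total degree, the same Pontryagin classes and the same $p$-parts have the same transfer class at $p$ (Theorem \ref{thm:sameparts}).
\item Under condition (a), equality of the $p$-parts is automatic (Corollary \ref{cor:parts}).
\end{itemize}

\subsection{Organization of the paper}

In {\bf Section \ref{sec:transfer}} we define the transfer classes and reduce the conjecture to the vanishing of a difference class. {\bf Section \ref{sec:adams}} relates the transfer classes to Adams operations; it contains Theorem \ref{thm:sameparts} and the argument for condition (b). In {\bf Section \ref{sec:parts}} we recover the $p$-parts of the degrees from the Pontryagin classes. {\bf Section \ref{sec:filtration}} treats condition (c) and completes the proofs of the three theorems.

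\subsection{Further remarks}

\begin{remark}
We do not prove the conjecture in full. For $n\ge12$ we leave open those total degrees for which some prime violates all of (a), (b) and (c). Such a prime has size at most about $n^{1/3}$, and its exponent in $d$ lies between about $2\log_pn$ and $n/(p-1)$. By Theorem \ref{thm:sameparts}, it can cause a failure only for two multidegrees with different $p$-parts.
\end{remark}

\begin{remark}
Theorem \ref{thm:sixth} produces new diffeomorphisms in all high dimensions, by a counting argument of the kind used in \cite{LW}. Let $d$ be the product of the first $2N$ primes. Grouping these primes in pairs gives $1\cdot3\cdots(2N-1)$ multidegrees of total degree $d$. For fixed $n$, the sums $\sum_i d_i^m$ with $m\le n$ take only polynomially many values as $N$ grows, and they determine the Chern classes. So arbitrarily many of these multidegrees give the same smooth manifold. None of them satisfies the hypothesis of Kreck and Traving.
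\end{remark}

\begin{remark}
Our functoriality formula parallels that of \cite{ABP}, whose notation we follow; the analytic theorems of that paper are not needed. The description of a complete intersection by fibrewise power maps, and its use in the Sullivan Conjecture, are due to Crowley and Nagy \cite{CN}, who work with degree-$d$ normal invariants and relate the problem to the Segal conjecture for the circle. Proposition \ref{prop:reduction} is a version of their reduction. Power maps of line bundles go back to Adams \cite{AdamsJ}, and their $p$-adic extension to Sullivan \cite{Sul}. The finite differences in \S\ref{ss:differences} are familiar from the study of stable self-maps of $\CP^\infty$; see McGibbon \cite{McG}. The use of the Adams filtration in \S\ref{ss:filtration} is the method of Kreck and Traving.
\end{remark}

\subsection{Notation}

We write $P=\CP^n$ and $P_m=\CP^m\subset P$. The hyperplane bundle is $H$ and $x=c_1(H)$. The ring $K=\Z[H^{\pm1}]/(H-1)^{n+1}$ is the complex K-theory of $P$, we put $K_p=K\otimes\Z_p$, and $\widetilde K_p$ is the reduced part. The Adams operations are $\psi^u$, and $\pi_i^s$ is the $i$-th stable stem.

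Inserting entries equal to $1$ does not change $X_n(\ud)$, so two multidegrees under comparison are always given the same length $k$. The total Pontryagin class of $X_n(\ud)$ is $(1+x^2)^{n+k+1}\prod_i(1+d_i^2x^2)^{-1}$. Hence $\ud$ and $\ud'$ have the same total degree and Pontryagin classes if and only if
\begin{equation}\label{eq:equiv}
\prod_i d_i=\prod_i d_i'\qquad\text{and}\qquad \sum_i d_i^{2m}=\sum_i (d_i')^{2m}\quad\text{for } 2\le 2m\le n .
\end{equation}
We then call them {\bf $n$-equivalent}. The {\bf $p$-parts} of $\ud$ are the numbers $p^{\nu_p(d_i)}$, unordered and counted with multiplicity.

\section{The transfer class of a complete intersection}\label{sec:transfer}

\subsection{Prelude: the signature orientation}\label{ss:prelude}

This subsection serves only as motivation. A generic linear projection $\pi:X_n(\ud)\to P$ has degree $d$, and the homological $L$-classes satisfy
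\[
\pi_*L_*(X_n(\ud))=\Big(\prod_i\sigma_{d_i}(x)\Big)\cap L_*(P),\qquad \sigma_u(x)=\frac{\tanh ux}{\tanh x}.
\]
Every positive even power of $x$ occurs in $\log(\tanh x/x)$, and the K-homology of $P$ is torsion free. So two multidegrees are $n$-equivalent exactly when they give the same class $\pi_*\sign_K(X_n(\ud))$. The factor $\sigma_u$ is the contribution of a cyclic branched cover of degree $u$, and composing two covers gives $\sigma_{uv}(x)=\sigma_u(x)\sigma_v(ux)$. Here the substitution $x\mapsto ux$ is the Adams operation $\psi^u$. We shall lift both the factorization and this identity to stable cohomotopy.

\subsection{Twisted stable cohomotopy of projective space}

We use two facts from Fujii's computation \cite{Fujii}. First, $[P,SO]=\wKO^{-1}(P)=0$. Second, $\wKO(P)$ is torsion free unless $n\equiv1\pmod4$, in which case its torsion subgroup is the image of $\wKO(S^{2n})=\Z/2$ under the collapse map $P\to S^{2n}$.

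Let $V$ be an oriented real virtual bundle of rank zero over $P$. Its Thom spectrum $P^V$ has one cell in each dimension $0,2,\dots,2n$. Put $\Pi^V=[P^V,S^0]$. If $V=E-F$, this is the group of fibrewise stable maps $S^E\to S^F$ over $P$, up to homotopy. By the first fact, an orientation preserving stable isomorphism between two virtual bundles over $P$ is unique up to homotopy when it exists. Thus $\Pi^V$ depends, up to canonical isomorphism, only on the class of $V$, and the fibrewise smash product makes
\[
\Pi=\bigoplus_{V\in\wKO(P)}\Pi^V
\]
a commutative ring. An orientation preserving linear isomorphism represents $1$. For complex bundles, the composite of $S^E\to S^F$ and $S^F\to S^{F'}$ represents the product, since the interchange of $F\oplus F$ is homotopic to the identity.

Restriction to a point defines the degree $\deg:\Pi^V\to\Z$. For $\theta\in\pi^s_{2n}$ let $\langle\theta\rangle_V$ be the composite of the collapse $P^V\to S^{2n}$ with $\theta$. These are exactly the classes that vanish on $P_{n-1}$, and
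\begin{equation}\label{eq:top}
f\cdot\langle\theta\rangle_V=\deg(f)\,\langle\theta\rangle_{V+W}\qquad\text{for } f\in\Pi^W .
\end{equation}

Fix a prime $p$. A map $P\to BSO^\wedge_p$ has an associated $p$-complete stable spherical fibration, and the same construction gives a ring $\Pi_p$ graded by $[P,BSO^\wedge_p]=\wKO(P)\otimes\Z_p$. For an ordinary virtual bundle $V$ we have $\Pi_p^V=\Pi^V\otimes\Z_p$. A homogeneous element $f\in\Pi_p^V$ with $\deg f=1$ is a trivialization of the spherical fibration of $V$. These elements therefore form the group
\[
\cG=[P,(G/O)^\wedge_p].
\]
Whitney sum makes $G/O$ an infinite loop space \cite{BV}. So $\cG$ is the value on $P$ of a cohomology theory, and it is a finitely generated $\Z_p$-module. We write it multiplicatively.

\subsection{Functoriality and base change}

\begin{defn}
Let $L$ be a complex line bundle over $P$ and let $u\ge1$. The {\bf transfer class} $\Sigma_u(L)\in\Pi^{L-L^u}$ is the class of the proper fibrewise map $L\to L^u$, $z\mapsto z^{\otimes u}$. It has degree $u$. The transfer class of a multidegree is
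\[
\Sigma(\ud)=\prod_i\Sigma_{d_i}(H)\in\Pi^{V},\qquad V=kH-\sum_iH^{d_i}.
\]
\end{defn}

We also need $p$-adic exponents. Let $\T=K(\Z_p,1)$ be the $p$-completed circle, regarded as a topological abelian group. A $p$-adic line bundle is a map to $B\T=BU(1)^\wedge_p$; over $P$ these are the bundles $H^a$ with $a\in\Z_p$. The associated spherical fibration is obtained from $E\T\to B\T$ by fibrewise suspension and completion. Multiplication by $u\in\Z_p$ on $\T$ induces a self-map of $E\T\to B\T$ of degree $u$ on the fibres. For an integer $u$, this is the completion of the $u$-th power map on circle bundles. We obtain classes $\Sigma_u(L)\in\Pi_p$ for all $u\in\Z_p$ and all $p$-adic line bundles $L$, extending the definition above.

\begin{prop}\label{prop:functorial}
For every map $f:P\to P$ we have $f^*\Sigma_u(L)=\Sigma_u(f^*L)$, and
\begin{equation}\label{eq:functorial}
\Sigma_{uv}(L)=\Sigma_u(L)\,\Sigma_v(L^u).
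\end{equation}
This holds in $\Pi$ for positive integers $u,v$, and in $\Pi_p$ for $u,v\in\Z_p$.
\end{prop}

\begin{proof}
Power maps commute with pull-back, and the $uv$-th power map is the composite $L\to L^u\to L^{uv}$.
\end{proof}

For $u\in\Z_p^\times$ we put
\[
\alpha_u(L)=u^{-1}\Sigma_u(L)\in\cG .
\]
The same construction defines a natural class $\alpha_u(L)\in[Y,(G/O)^\wedge_p]$ for a $p$-adic line bundle over any finite complex $Y$. It is trivial when $L$ is trivial. For an ordinary line bundle,
\begin{equation}\label{eq:conj}
\alpha_u(L^{-1})=\alpha_u(L)\quad(u\ge1 \text{ an integer prime to } p),\qquad \alpha_{-1}(L)=1 .
\end{equation}
Indeed, conjugation gives real isomorphisms $L\cong L^{-1}$ and $L^u\cong L^{-u}$ that intertwine the power maps. Both reverse orientation, so the resulting isomorphism of virtual bundles preserves it. This proves the first identity. The class $\Sigma_{-1}(L)$ is represented by conjugation itself. Its negative is represented by the sum of conjugation and a reflection of a trivial line, which is an orientation preserving linear isomorphism. This proves the second.

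\subsection{The difference class}

Let $\ud,\ud'$ be $n$-equivalent, with transfer classes in $\Pi^V$ and $\Pi^{V'}$. The bundles $V$ and $V'$ have the same Pontryagin classes, so $V-V'$ is torsion. If $V=V'$, let $C$ be a point. Otherwise let $C=S^{2n}\cup_2e^{2n+1}$. By Fujii's second fact there are, in both cases, a map $c:P\to C$ and an oriented virtual bundle $\zeta$ of rank zero over $C$ such that
\[
V=V'+c^*\zeta .
\]
Let $R=C^\zeta$, let $\iota:S^0\to R$ be the inclusion of the bottom cell, and let $U:P^{c^*\zeta}\to R$ be the map of Thom spectra induced by $c$. The {\bf difference class} is
\[
D=\Sigma(\ud)\cdot\iota-\Sigma(\ud')\cdot U\ \in\ [P^V,R].
\]
Its degree, that is, its restriction to $\pi_0R=\Z$, is zero. We write $D_p$ for its image in $[P^V,R]\otimes\Z_p$. Since $[P^V,R]$ is finitely generated, $D=0$ if and only if every $D_p$ vanishes. At odd primes $C$ becomes contractible. Hence
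\begin{equation}\label{eq:Dp}
D_p=\Sigma(\ud)-\Sigma(\ud')\in\Pi_p^V\qquad\text{if $p$ is odd or $V=V'$.}
\end{equation}

Recall that a normal $(n-1)$-smoothing of a manifold over a space $B\to BO$ is an $n$-connected lift to $B$ of its stable normal bundle. We use the following result.

\begin{thm}[{Kreck \cite[\S8, Proposition 10]{Kreck}; see also \cite{CN}}]\label{thm:kreck}
Let $n\ge3$. Two $n$-dimensional complete intersections with the same total degree, Pontryagin classes and Euler characteristic are diffeomorphic if they admit bordant normal $(n-1)$-smoothings over a common space $B\to BO$.
\end{thm}

Kreck takes for $B$ the normal $(n-1)$-type. The form stated here follows by passing to the Moore--Postnikov factorization of $B\to BO$.

\begin{prop}\label{prop:reduction}
Let $n\ge3$ and let $\ud,\ud'$ be $n$-equivalent. If $D=0$ and the Euler characteristics agree, then $X_n(\ud)$ and $X_n(\ud')$ are diffeomorphic.
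\end{prop}

\begin{proof}
Use coordinates $[w_0:\dots:w_n:z_1:\dots:z_k]$ on $\CP^{n+k}$. The complement of $\{w=0\}$ is the total space of $kH$ over $P$. For generic forms $f_i(w)$ of degrees $d_i$, the section $(f_i)$ is transverse to the power map $kH\to\bigoplus H^{d_i}$. Its preimage is given by the equations $z_i^{d_i}=f_i(w)$. These have no solution with $w=0$, so they define a smooth complete intersection $X=X_n(\ud)$. The stable normal bundle of $X$ is the pull-back of $-TP-V$. By the Pontryagin--Thom construction and Atiyah duality \cite{Atiyah}, the bordism class of $X\to P$ with this normal structure is
\[
\Sigma(\ud)\in[P^V,S^0]=\pi_0(P^{-TP-V}).
\]
The map $X\to P$ is $n$-connected by the Lefschetz theorem. The same holds for $X'=X_n(\ud')$.

Give $B=P\times C$ the stable bundle $(-TP-V)\times\zeta$. Its $2n$-dimensional bordism group is $[P^V,R]$. Map $X$ to $B$ through $P\times\{*\}$, and $X'$ through the graph of $c$. Both maps are normal $(n-1)$-smoothings, because $C$ is $(2n-1)$-connected. Their bordism classes are $\Sigma(\ud)\cdot\iota$ and $\Sigma(\ud')\cdot U$. Now apply Theorem \ref{thm:kreck}.
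\end{proof}

\section{Compatibility of transfer classes and Adams operations}\label{sec:adams}

Throughout this section $p$ is a fixed prime. For odd $p$ let $g>1$ be an integer that generates $\Z_p^\times$ topologically. For $p=2$ let $g=5$.

\subsection{Extension from line bundles to K-theory}\label{ss:differences}

For $a\in\Z_p$ we regard $H^a$ as the element $\sum_i\binom ai(H-1)^i$ of $K_p$. The operations $\psi^u(H^a)=H^{ua}$ define a continuous action of $\Z_p^\times$ on $K_p$.

\begin{prop}\label{prop:linear}
For every $u\in\Z_p^\times$ there is a unique homomorphism of $\Z_p$-modules $A_u:K_p\to\cG$ such that $A_u(H^a)=\alpha_u(H^a)$ for all $a\in\Z_p$. It satisfies
\begin{equation}\label{eq:cocycle}
A_{uv}(\kappa)=A_u(\kappa)\,A_v(\psi^u\kappa),\qquad A_{-u}=A_u=A_u\circ\psi^{-1},\qquad A_u(1)=1 .
\end{equation}
\end{prop}

\begin{proof}
Let $a_0,\dots,a_{n+1}\in\Z_p$, and consider the line bundle $\mathcal L=H^{a_0}\boxtimes\dots\boxtimes H^{a_{n+1}}$ over $Y=P^{n+2}$. For $1\le i\le n+1$, let $\varepsilon_i:Y\to Y$ replace the $i$-th coordinate by the base point. In any cohomology theory, $\prod_{i\ge1}(\varepsilon_i^*-1)$ takes values in the classes pulled back from $P_+\wedge P^{\wedge(n+1)}$, by the stable splitting of a product. This space is $(2n+1)$-connected, so such classes vanish on the diagonal $P\subset Y$. Applying this to $\alpha_u(\mathcal L)$ gives
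\[
\prod_{S\subset\{1,\dots,n+1\}}\alpha_u\big(H^{a_0+\sum_{i\in S}a_i}\big)^{(-1)^{|S|}}=1 .
\]
Thus the homomorphism $[a]\mapsto\alpha_u(H^a)$ from the group ring $\Z[\Z_p]$ to $\cG$ vanishes on $I^{n+1}$, where $I$ is the augmentation ideal. Its restriction to integer exponents factors through $K$, and we let $A_u$ be the $\Z_p$-linear extension.

Given $M$, choose $N$ such that $p^M$ divides $\binom{p^N}{i}$ for $1\le i\le n$. Then, for all $a,t\in\Z_p$,
\[
[a+p^Nt]-[a]=[a]\big([t]^{p^N}-1\big)\in p^M\Z[\Z_p]+I^{n+1}.
\]
So $a\mapsto\alpha_u(H^a)$ is continuous, and $A_u(H^a)=\alpha_u(H^a)$ for all $a\in\Z_p$.

The first identity in \eqref{eq:cocycle} follows from \eqref{eq:functorial}. By \eqref{eq:conj}, $A_{-1}$ is trivial. The first identity applied to $u\cdot(-1)$ and to $(-1)\cdot u$ then gives the second. The third holds because $\alpha_u$ of the trivial bundle is trivial.
\end{proof}

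\begin{lemma}\label{lem:theta}
For every $u\in\Z_p^\times$ there is an endomorphism $\theta_u$ of $\widetilde K_p$, commuting with the Adams operations, such that on $\widetilde K_p$
\[
A_u=A_g\circ\theta_u\qquad\text{and}\qquad(\psi^g-1)\theta_u=\psi^{\pm u}-1
\]
for one choice of sign. If $p=2$ and $u=\pm5^t$ with $t\in\Z_2$, one can take $\theta_u=\sum_{r\ge1}\binom tr(\psi^5-1)^{r-1}$.
\end{lemma}

\begin{proof}
We first show that $u\mapsto A_u$ is continuous. Fix $M$, and let $\Gamma\subset\Z_p^\times$ be an open subgroup that acts trivially on $K_p/p^M$. By \eqref{eq:cocycle}, $u\mapsto A_u$ is a homomorphism from $\Gamma$ to $\operatorname{Hom}(K_p,\cG/\cG^{p^M})$. It is therefore trivial on the subgroup of $p^M$-th powers in $\Gamma$, which is open. By \eqref{eq:cocycle} again, $A_u$ modulo $\cG^{p^M}$ is constant on the cosets of this subgroup.

For a positive integer $t$, \eqref{eq:cocycle} gives $A_{g^t}=A_g\circ(1+\psi^g+\dots+(\psi^g)^{t-1})$. One of $\pm u$ is a limit of positive powers of $g$, and $A_{-u}=A_u$. Since $\operatorname{End}(\widetilde K_p)$ is compact, we may take for $\theta_u$ a limit point of the corresponding sums. For $p=2$ the operator $\psi^5-1$ is topologically nilpotent, being triangular with even diagonal entries $5^m-1$. The sums then converge to the stated series.
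\end{proof}

We shall use that $\psi^g-1$ is injective on $\widetilde K_p$, its eigenvalues being $g^m-1$ for $1\le m\le n$. Also, by \eqref{eq:equiv} and the Chern character, $n$-equivalent multidegrees satisfy
\begin{equation}\label{eq:anti}
(1+\psi^{-1})\sum_i\big(H^{d_i}-H^{d_i'}\big)=0 .
\end{equation}

\begin{lemma}\label{lem:tate}
The group $\ker(1+\psi^{-1})/\operatorname{im}(1-\psi^{-1})$, formed in $K_p$, is zero unless $p=2$ and $n$ is odd. In that case it has order two and is generated by $(H-1)^n$.
\end{lemma}

\begin{proof}
Put $z=H-1$ and $y=H+H^{-1}-2=H^{-1}z^2$. The elements $y^i$ with $2i\le n$ and $y^iz$ with $2i+1\le n$ form a basis. We have
\[
(1+\psi^{-1})y^i=2y^i,\qquad(1+\psi^{-1})y^iz=y^{i+1},\qquad(1-\psi^{-1})y^iz=y^i(2z-y).
\]
So the kernel is spanned by the elements $y^i(2z-y)$ with $2i+2\le n$, together with $y^{(n-1)/2}z=z^n$ if $n$ is odd. The image is spanned by the same elements, with $2z^n$ in place of $z^n$.
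\end{proof}

\begin{lemma}\label{lem:top}
Let $p=2$ and let $n$ be odd. Then $A_5((H-1)^n)=1+\langle\omega\rangle_0$ for some $\omega\in\pi^s_{2n}$ with $2\omega=0$.
\end{lemma}

\begin{proof}
Apply $\prod_{i=1}^n(1-\varepsilon_i^*)$ to $\alpha_5(H\boxtimes\dots\boxtimes H)$ on $P^n$. The result is pulled back from $P^{\wedge n}$, and its restriction to the diagonal is $A_5((H-1)^n)$. The diagonal $P\to P^{\wedge n}$ is homotopic to the collapse onto $S^{2n}=P_1^{\wedge n}$. Hence $A_5((H-1)^n)$ is pulled back from the class $\bar\omega\in\pi_{2n}((G/O)^\wedge_2)$ whose image in $[P_1^n,(G/O)^\wedge_2]$ is
\[
\prod_{S\subset\{1,\dots,n\}}\alpha_5\Big(\bigotimes_{i\in S}\mathrm{pr}_i^*H\Big)^{(-1)^{n-|S|}} .
\]
This image determines $\bar\omega$, because the top cell of $P_1^n$ splits off stably. Simultaneous conjugation on the factors of $P_1^n$ fixes it, by \eqref{eq:conj}, and has degree $(-1)^n=-1$. So $2\bar\omega=0$.

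The virtual bundle underlying $\bar\omega$ is $1-5^n$ times the realification of the Bott class of $S^{2n}$. Since $2n\equiv2\pmod4$, the group $\pi_{2n}BSO$ has order at most two and $\pi_{2n}SO=0$. Thus the bundle is trivial, and $\bar\omega$ lifts to $\pi_{2n}(SG^\wedge_2)=\pi^s_{2n}\otimes\Z_2$, which injects into $\pi_{2n}((G/O)^\wedge_2)$. The lift is the required $\omega$.
\end{proof}

\subsection{Multidegrees with the same $p$-parts}

\begin{thm}\label{thm:sameparts}
If $\ud$ and $\ud'$ are $n$-equivalent and have the same $p$-parts, then $\Sigma(\ud)=\Sigma(\ud')$ in $\Pi_p$, and $D_p=0$.
\end{thm}

\begin{proof}
After reordering, write $d_i=q_iu_i$ and $d_i'=q_iu_i'$, where $q_i$ is a power of $p$ and $u_i,u_i'$ are prime to $p$.

\smallskip\noindent
{\bf Step 1}: The two classes differ by a value of $A_g$.

By \eqref{eq:functorial} and Lemma \ref{lem:theta},
\[
\Sigma_{d_i}(H)=\Sigma_{q_i}(H)\,\Sigma_{u_i}(H^{q_i})=u_i\,\Sigma_{q_i}(H)\,A_g\big(\theta_{u_i}(H^{q_i}-1)\big).
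\]
Since $\prod u_i=\prod u_i'$, it follows that
\[
\Sigma(\ud)=\Sigma(\ud')\,A_g(\kappa),\qquad\kappa=\sum_i(\theta_{u_i}-\theta_{u_i'})(H^{q_i}-1)\in\widetilde K_p .
\]
By Lemma \ref{lem:theta}, $(\psi^g-1)(1+\psi^{-1})\kappa$ is the left side of \eqref{eq:anti}. Hence $(1+\psi^{-1})\kappa=0$. By \eqref{eq:cocycle}, $A_g$ is trivial on the image of $1-\psi^{-1}$. Lemma \ref{lem:tate} now gives $A_g(\kappa)=1$, except possibly when $p=2$ and $n$ is odd. We assume this in the next two steps.

\smallskip\noindent
{\bf Step 2}: The case of even total degree.

By Lemmas \ref{lem:tate} and \ref{lem:top}, $A_g(\kappa)$ is $1$ or $1+\langle\omega\rangle_0$. By \eqref{eq:top}, $\Sigma(\ud')\langle\omega\rangle_0=d\,\langle\omega\rangle_{V'}=0$. So $\Sigma(\ud)=\Sigma(\ud')$.

\smallskip\noindent
{\bf Step 3}: The case of odd total degree.

Now all $q_i$ equal $1$. Write $u_i=\pm5^{t_i}$ and $u_i'=\pm5^{t_i'}$. The operator $\sum_i(\theta_{u_i}-\theta_{u_i'})$ is a power series in $\psi^5-1$ with constant term $\sum t_i-\sum t_i'$. This term vanishes because the total degrees agree. Thus $\kappa=(\psi^5-1)\kappa_1$ with $\kappa_1\in\widetilde K_2$, and $(1+\psi^{-1})\kappa_1=0$ by the injectivity of $\psi^5-1$. The automorphism $\psi^5$ acts trivially on the group of order two in Lemma \ref{lem:tate}. So $\kappa$ lies in the image of $1-\psi^{-1}$, and $A_g(\kappa)=1$.

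\smallskip
We have shown that $\Sigma(\ud)=\Sigma(\ud')$ in $\Pi_p$ in all cases. For $p=2$ this includes the equality of $V$ and $V'$ in $\wKO(P)\otimes\Z_2$. As $V-V'$ is $2$-torsion, it gives $V=V'$. So $D_p=0$ by \eqref{eq:Dp}.
\end{proof}

\subsection{Weights at odd primes}

The next argument makes no assumption on the $p$-parts.

\begin{lemma}\label{lem:weights}
Let $p$ be odd, let $\ud,\ud'$ be $n$-equivalent and let $1\le m\le n$. Suppose that $p-1$ does not divide $m$, or that $\pi^s_{2m}$ has no $p$-torsion. If $D_p$ vanishes on $P_{m-1}$, then it vanishes on $P_m$.
\end{lemma}

\begin{proof}
Let $f:P\to P$ raise the coordinates to the $g$-th power. By Proposition \ref{prop:functorial},
\[
\Sigma_g(H)\,f^*\Sigma_{d_i}(H)=\Sigma_{gd_i}(H)=\Sigma_{d_i}(H)\,\Sigma_g(H^{d_i}).
\]
Hence $f^*\Sigma(\ud)=\Sigma(\ud)\,\gamma$ with $\gamma=A_g(\sum_iH^{d_i}-kH)\in\cG$. By \eqref{eq:anti} and Lemma \ref{lem:tate}, the multidegree $\ud'$ gives the same element $\gamma$. So $f^*D_p=\gamma D_p$.

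On $P_m$ we have $D_p=\langle\theta\rangle_V$ for some $\theta\in\pi^s_{2m}\otimes\Z_p$. This is zero if $\pi^s_{2m}$ has no $p$-torsion. In general $f$ preserves $P_m$ and has degree $g^m$ there. So on $P_m$, by \eqref{eq:top},
\[
f^*D_p=g^m\langle\theta\rangle_{f^*V}=g^m\gamma D_p .
\]
Since $\gamma$ is invertible, $(g^m-1)D_p=0$ on $P_m$. If $p-1$ does not divide $m$, then $g^m-1$ is a $p$-adic unit.
\end{proof}

\begin{cor}\label{cor:weights}
If $p$ is odd and $n<(p-1)(p^2-p-1)$, then $D_p=0$ for all $n$-equivalent $\ud,\ud'$.
\end{cor}

\begin{proof}
Put $q=2p-2$. The Adams--Novikov spectral sequence of the sphere at $p$ has the following properties \cite[Chapters 4 and 5]{Rav}: $E_2^{s,t}=0$ unless $q$ divides $t$; $E_2^{0,t}=0$ for $t\ne0$; and $E_2^{2r,t}=0$ for $t<rpq$. A nonzero class in a positive stem divisible by $q$ therefore has filtration $2r\ge q$. Its stem is at least
\[
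r(pq-2)\ge2(p-1)(p^2-p-1)>2n .
\]
So Lemma \ref{lem:weights} applies for every $m\le n$. The induction starts because $D_p$ has degree zero.
\end{proof}

\section{The $p$-parts of a multidegree}\label{sec:parts}

For $e\ge1$ let $N_e$ and $N_e'$ be the numbers of entries of $\ud$ and $\ud'$ that are divisible by $p^e$. These sequences are non-increasing and they determine the $p$-parts. If the total degrees agree, both have sum $\nu=\nu_p(d)$.

\begin{prop}\label{prop:parts}
Let $n\ge2$, and let $\ud,\ud'$ be $n$-equivalent with different $p$-parts. Let $e$ be the least index with $N_e\ne N_e'$, and put $b=|N_e-N_e'|$. Then
\[
b\,p^{e-1}(p-1)>n\qquad\text{and}\qquad\nu\ge e(b+1).
\]
\end{prop}

\begin{proof}
We may assume that $N_e=N_e'+b$. The two sequences have the same sum, so $N_f'>N_f$ for some $f>e$. Hence $N_e'\ge1$ and $N_e\ge b+1$. This gives $\nu\ge eN_e\ge e(b+1)$.

By \eqref{eq:equiv}, the series $\prod_i\sinh(d_ix/2)/\sinh(x/2)$ is the same modulo $x^{n+1}$ for $\ud$ and for $\ud'$. Substitute $\exp(x)=1+z$. The $i$-th factor becomes
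\[
(1+z)^{(1-d_i)/2}\prod_{m\mid d_i,\ m>1}\Phi_m(1+z),
\]
where $\Phi_m$ is the cyclotomic polynomial. We have $\sum d_i\equiv\sum d_i'\pmod2$, since $\sum d_i^2=\sum(d_i')^2$. Also $\Phi_m(1+z)$ is a unit of $\Z_p[[z]]$ unless $m$ is a power of $p$. Put $E_f=\Phi_{p^f}(1+z)$. It follows that $\prod_fE_f^{N_f}$ and $\prod_fE_f^{N_f'}$ agree modulo $z^{n+1}$ up to a unit $\eta$ of $\Z_p[[z]]$. Cancelling common factors in $\mathbb Q_p[[z]]$, we obtain
\begin{equation}\label{eq:newton}
E_e^{\,b}\,F\equiv\eta\,F'\pmod{z^{n+1}} .
\end{equation}
Here $F$ and $F'$ are products of polynomials $E_f$ with $f>e$, with $\mu-b$ and $\mu$ factors respectively, for some $\mu$.

Put $\ell=p^{e-1}(p-1)$, and give a monomial $az^i$ the weight $\nu_p(a)+i/\ell$. The polynomial $E_f$ is Eisenstein of degree $p^{f-1}(p-1)$, with constant term $p$. So the terms of least weight are $p+z^\ell$ in $E_e$, and $p$ alone in $E_f$ for $f>e$. In $\eta$ the only term of least weight is the constant one. Consequently the coefficient of $z^{b\ell}$ has valuation exactly $\mu-b$ on the left of \eqref{eq:newton}, and valuation greater than $\mu-b$ on the right. This forces $b\ell>n$.
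\end{proof}

\begin{cor}\label{cor:parts}
Let $n\ge4$. If $\ud,\ud'$ are $n$-equivalent and $\nu_p(d)\le2j_p(n)+1$, then they have the same $p$-parts.
\end{cor}

\begin{proof}
Suppose that the $p$-parts differ. Let $e,b$ be as in Proposition \ref{prop:parts} and put $j=j_p(n)$. We show that $\nu\ge2j+2$. This is clear if $e>j$. Otherwise put $r=j-e\ge0$. Since $p^{j-1}(p-1)\le n$, the proposition gives $b>p^r\ge r+1$.

If $e\ge2$, then $\nu\ge e(r+3)\ge2e+2(r+1)=2j+2$.

If $e=1$, then $b$ is also the difference between the numbers of entries prime to $p$. For odd $p$ we have $p-1\le n$, and comparing the sums of $(p-1)$-th powers modulo $p$ shows that $p$ divides $b$. For $p=2$, comparing the sums of fourth powers shows that $16$ divides $b$. Together with $b>p^r$, this gives $b\ge2r+3$ in both cases. Hence $\nu\ge b+1\ge2r+4=2j+2$.
\end{proof}

\section{Adams filtration and the classification theorems}\label{sec:filtration}

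\subsection{Highly divisible total degrees}\label{ss:filtration}

Let $\mathcal A$ be the mod $p$ Steenrod algebra. Filtration will mean mod $p$ Adams filtration. We call an integer $s\ge1$ {\bf clear} if
\[
\Ext_{\mathcal A}^{s,s+2m}(\F_p,\F_p)=0\qquad\text{for }1\le m\le n .
\]
The vanishing theorems of Adams and Liulevicius \cite[Theorem 3.4.5]{Rav} give $\Ext_{\mathcal A}^{s,t}(\F_p,\F_p)=0$ for $0<t-s<\lambda_p(s)$. So $s$ is clear whenever $2n<\lambda_p(s)$.

\begin{lemma}\label{lem:filtration}
Let $W\in\wKO(P)$, and let $\delta\in[P^W,R]$ have degree zero and filtration at least $s$. If $s$ is clear, then $\delta$ has filtration at least $s+1$.
\end{lemma}

\begin{proof}
The quotient $R/S^0$ is zero or a mod $2$ Moore spectrum with bottom cell in dimension $2n$. In stems at most $2n$, its Adams $E_2$-term is concentrated in filtration zero. Since $s$ is clear, $\Ext_{\mathcal A}^{s,s+2m}(H^*R,\F_p)=0$ for $1\le m\le n$. Filtering $H^*(P^W)$ by degree, we see that restriction to the bottom cell,
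\[
\Ext_{\mathcal A}^{s,s}\big(H^*R,H^*(P^W)\big)\longrightarrow\Ext_{\mathcal A}^{s,s}(H^*R,\F_p)=\F_p ,
\]
is injective. The group on the right detects $p^s\in\pi_0R=\Z$, so it is hit by no differential. A permanent cycle representing $\delta$ in filtration $s$ therefore maps to zero, because $\delta$ has degree zero. Hence that cycle is zero.
\end{proof}

A class in $\Pi^W$ whose degree is divisible by $p$ induces zero in mod $p$ cohomology, so it has filtration at least one. By \eqref{eq:functorial}, each of $\Sigma(\ud)$ and $\Sigma(\ud')$ is a product containing $\nu_p(d)$ factors of the form $\Sigma_p(L)$. The filtration of a product is at least the sum of the filtrations. Thus
\begin{equation}\label{eq:filt}
D\text{ has filtration at least }\nu_p(d).
\end{equation}
By convergence of the Adams spectral sequence, $D_p=0$ if $D$ has infinite filtration. Since $\lambda_p$ is increasing, Lemma \ref{lem:filtration} gives the following.

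\begin{cor}\label{cor:filtration}
If $\ud,\ud'$ are $n$-equivalent and $2n<\lambda_p(\nu_p(d))$, then $D_p=0$.
\end{cor}

\subsection{The case of arbitrary dimension}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\ud,\ud'$ be $n$-equivalent of total degree $d$. Under condition (a), $D_p=0$ by Corollary \ref{cor:parts} and Theorem \ref{thm:sameparts}. Under (b) it vanishes by Corollary \ref{cor:weights}, and under (c) by Corollary \ref{cor:filtration}. So $D=0$, and Proposition \ref{prop:reduction} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sixth}]
The case $n=3$ is known \cite{Wall,Jupp}, so let $n\ge4$. By hypothesis $\nu_p(d)\le5$ for all $p$. Since $j_2(n)\ge3$, the prime $2$ satisfies (a). If an odd prime violates (b), then $n\ge p(p-1)$. In that case $j_p(n)\ge2$, and the prime satisfies (a).
\end{proof}

\subsection{The case of dimension at most eleven}

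\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $4\le n\le11$ and let $\ud,\ud'$ be $n$-equivalent. By Proposition \ref{prop:reduction}, it suffices to show that $D_p=0$ for every prime $p$. We have just seen that each of (a), (b) and (c) implies this. Write $\nu=\nu_p(d)$.

\smallskip\noindent
{\bf Step 1}: Odd primes.

Condition (b) holds for $p\ge5$, and for $p=3$ when $n\le9$. For $p=3$ and $n=10$ we have $j_3(10)=2$ and $\lambda_3(6)=22$. So (a) holds if $\nu\le5$, and (c) holds if $\nu\ge6$. Finally let $p=3$ and $n=11$. The multidegrees are $10$-equivalent, so by \eqref{eq:Dp} and the case just treated, $D_3$ vanishes on $P_{10}$. Lemma \ref{lem:weights} with $m=11$ gives $D_3=0$.

\smallskip\noindent
{\bf Step 2}: The prime $2$ for $n\le8$.

For $4\le n\le7$ we have $j_2(n)=3$ and $\lambda_2(8)=15$. So (a) holds if $\nu\le7$, and (c) holds if $\nu\ge8$. For $n=8$ we have $j_2(8)=4$ and $\lambda_2(10)=18$. So (a) holds if $\nu\le9$, and (c) holds if $\nu\ge10$.

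\smallskip\noindent
{\bf Step 3}: The prime $2$ for $9\le n\le11$.

Every $s\ge12$ is clear, because $\lambda_2(12)=23$. The integer $s=11$ is clear as well: $\lambda_2(11)=19$, and $\Ext_{\mathcal A}(\F_2,\F_2)$ vanishes above filtration $6$ in stem $20$ and above filtration $10$ in stem $22$ \cite[Appendix A3]{Rav}. By Lemma \ref{lem:filtration}, it suffices to show that $D$ has filtration at least $11$. In view of \eqref{eq:filt} and Theorem \ref{thm:sameparts}, we may assume that $\nu\le10$ and that the $2$-parts differ.

Proposition \ref{prop:parts} gives $2^{e-1}b\ge10$ and $e(b+1)\le\nu\le10$. For $e=1,2,3,4$ the first inequality requires $b\ge10,5,3,2$ respectively, and each of these contradicts the second. So $e=5$, $b=1$ and $\nu=10$. As in the proof of that proposition, after exchanging $\ud$ and $\ud'$ if necessary we have $N_5\ge2$. Hence
\[
(N_1,N_2,\dots)=(2,2,2,2,2,0,\dots),\qquad(N_1',N_2',\dots)=(2,2,2,2,1,1,0,\dots).
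\]
The nontrivial $2$-parts are therefore $32,32$ for $\ud$ and $16,64$ for $\ud'$.

Put $\Sigma_0=\Sigma_{16}(H)\,\Sigma_{32}(H)$, a class of filtration at least $9$. By \eqref{eq:functorial},
\[
\Sigma(\ud)=\Sigma_0\,S\qquad\text{and}\qquad\Sigma(\ud')=\Sigma_0\,S',
\]
where $S$ and $S'$ are products of transfer classes, both of the even degree $d/2^9$. So $D=\Sigma_0\,\delta$, where $\delta=S\cdot\iota-S'\cdot U$ has degree zero and filtration at least one. The integer $s=1$ is clear, since $\Ext^1_{\mathcal A}(\F_2,\F_2)$ is concentrated in the stems $2^i-1$. By Lemma \ref{lem:filtration}, $\delta$ has filtration at least two. Hence $D$ has filtration at least $11$.
\end{proof}

\end{document}
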